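\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\GW}{\mathbb{GW}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calj}{\mathcal{J}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\VCyc}{\mathcal{VC}\mathrm{yc}}
\newcommand{\Cyc}{\mathcal{C}\mathrm{yc}}
\newcommand{\Fin}{\mathcal{F}\mathrm{in}}
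\newcommand{\Catperf}{\mathrm{Cat}^{\mathrm{perf}}}
\newcommand{\Catp}{\mathrm{Cat}^{\mathrm{p}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\minf}{\langle -\infty\rangle}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Or}{Or}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
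\renewcommand{\theenumi}{\roman{enumi}}

\title[The Farrell-Jones Conjecture, wreath products and $L$-theory]
{On the $K$-theoretic Farrell-Jones Conjecture, finite wreath products and $L$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $K$-theoretic Farrell-Jones Conjecture with coefficients in
stable $\infty$-categories implies the Full Farrell-Jones Conjecture. Thus it passes
to overgroups of finite index and to finite wreath products, and it implies the
$L$-theoretic conjecture, in particular for crossed product rings with twisted
involutions. The $L$-theoretic conjecture is obtained even with coefficients
in arbitrary Poincar\'e $\infty$-categories.
\end{abstract}

\maketitle

\section*{Introduction}

The \emph{Farrell-Jones Conjecture}~\cite{FJ} reduces the algebraic $K$- and
$L$-theory of a group ring to that of the virtually cyclic subgroups. Each of its
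versions asserts that an \emph{assembly map}
\begin{equation}\label{eq:assembly}
H_n^G\bigl(E_{\calf}(G);\bfE_{\calc}\bigr) \to \pi_n\bfE(\calc_{hG})
\end{equation}
is bijective for all $n \in \IZ$ when $\calf$ is the family $\VCyc$ of virtually cyclic
subgroups. Here $\calc$ is a category with an action of the group $G$, and its homotopy
colimit $\calc_{hG}$ plays the role of the group ring. The functor $\bfE$ is non-connective
$K$-theory $\bfK$ or $L$-theory with decoration $\minf$, and $E_{\calf}(G)$ is the
classifying space of $\calf$. For background and applications we refer
to~\cite{Lbook,Lsurvey}.

Additive $G$-categories were introduced as coefficients by Bartels-Reich~\cite{BR}.
Bartels-L\"uck proved that the resulting $L$-theoretic conjecture includes the one for
crossed product rings with twisted involutions and is equivalent to its fibered
version~\cite[Theorems~0.4 and~0.7]{BL}. It is therefore inherited by subgroups
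and directed colimits. Their method does not reach overgroups of finite index. To
have this property one demands the conjecture for all wreath products
$G \wr F = G^F \rtimes F$ with finite groups $F$, see~\cite{FR,BLRR}. Moreover, the $K$- and
the $L$-theoretic conjecture have been treated as two separate statements with
parallel proofs. We show that a single $K$-theoretic statement about $G$ itself implies all
of this, provided that one admits stable $\infty$-categories as coefficients,
as Bunke-Kasprowski-Winges do in~\cite{BKW}.

\begin{definition}[$K$-theoretic Farrell-Jones Conjecture with higher coefficients]
\label{def:higher}
A \emph{stable $G$-category} is a small idempotent complete stable $\infty$-category
with a $G$-action. The group $G$ satisfies the \emph{$K$-theoretic Farrell-Jones Conjecture
with higher coefficients relative to $\calf$} if~\eqref{eq:assembly} is bijective for
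$\bfE = \bfK$, all stable $G$-categories $\calc$ and all $n \in \IZ$. If no family is mentioned,
we mean $\calf = \VCyc$.
\end{definition}

Left exact or right exact $\infty$-categories lead to the same conjecture, since
$\bfK$ factors through stabilization and idempotent completion, and these preserve colimits.

\begin{definition}[Full Farrell-Jones Conjecture, {\cite[Section~8]{Lsurvey}}]
\label{def:full}
The group $G$ satisfies the \emph{Full Farrell-Jones Conjecture} if for every finite
group $F$ the group $G \wr F$ satisfies the $K$-theoretic conjecture with coefficients in
additive categories, the $L$-theoretic conjecture with coefficients in additive
categories with involution, and the $K$-theoretic conjecture with higher coefficients.
\end{definition}

Our main result follows. In it, $\phi^*\calf$ is the family of subgroups whose image under
$\phi$ lies in $\calf$. Poincar\'e categories and their localizing invariants are
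recalled in Section~\ref{sec:poincare}. The main examples of such invariants are
$L^{\minf}$ and non-connective Grothendieck-Witt theory.

\begin{theorem}\label{the:main}
The following assertions are equivalent for a group $G$.
\begin{enumerate}
\item\label{main:surj} The map~\eqref{eq:assembly} is surjective for $\bfE = \bfK$,
$\calf = \VCyc$, $n = 0$ and all stable $G$-categories $\calc$;
\item\label{main:K} $G$ satisfies the $K$-theoretic Farrell-Jones Conjecture with higher
coefficients;
\item\label{main:full} $G$ satisfies the Full Farrell-Jones Conjecture;
\item\label{main:poincare} For every finite group $F$, every homomorphism
$\phi \colon \Gamma \to G \wr F$, every Poincar\'e $\Gamma$-category $\calb$ and every
localizing invariant $\bfE$ of Poincar\'e categories, the assembly map
\[
H_n^{\Gamma}\bigl(E_{\phi^*\VCyc}(\Gamma);\bfE_{\calb}\bigr) \to \pi_n\bfE(\calb_{h\Gamma})
\]
is bijective for all $n \in \IZ$.
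\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:commensurable}
The class of groups which satisfy the $K$-theoretic Farrell-Jones Conjecture with higher
coefficients is closed under commensurability and under wreath products with finite groups.
\end{corollary}

\begin{corollary}\label{cor:crossed}
Let $\Gamma$ be commensurable to a group which satisfies the $K$-theoretic Farrell-Jones
Conjecture with higher coefficients. Then for every crossed product ring with involution
$R \ast_{c,\tau,w} \Gamma$ in the sense of~\cite[Section~4]{BL} and all $n \in \IZ$ the assembly map
\[
H_n^{\Gamma}\bigl(E_{\VCyc}(\Gamma);\bfL^{\minf}_{R,c,\tau,w}\bigr)
\to L_n^{\minf}(R \ast_{c,\tau,w} \Gamma)
\]
is bijective.
\end{corollary}

The well known consequences of the Full Farrell-Jones Conjecture, see~\cite{Lsurvey}, are
thus consequences of the $K$-theoretic conjecture alone. Among them are the Novikov Conjecture
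and the Borel Conjecture in dimensions $\geq 5$. Theorem~\ref{the:main} also gives
information about groups for which the Full Farrell-Jones Conjecture is known. We are not aware of an earlier
proof of the next statement.

\begin{corollary}\label{cor:known}
The Farrell-Jones Conjecture for $L^{\minf}$ and for non-connective Grothendieck-Witt theory
holds with coefficients in arbitrary Poincar\'e categories for hyperbolic groups,
finite dimensional $\mathrm{CAT}(0)$-groups, virtually solvable groups, subgroups of
$\mathrm{GL}_n(\mathbb{Q})$, and mapping class groups of closed orientable surfaces with
finitely many punctures.
\end{corollary}

If only additive categories are wanted in the conclusion, one can do with linear algebra over $\IZ$ in
the hypothesis.

\begin{theorem}\label{the:linear}
Suppose that~\eqref{eq:assembly} is surjective for $\bfE = \bfK$, $\calf = \VCyc$, $n = 0$ and
all $\IZ$-linear stable $G$-categories $\calc$. Then for every finite group $F$ the group
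$G \wr F$ satisfies the $K$-theoretic conjecture with coefficients in additive categories and
the $L$-theoretic conjecture with coefficients in additive categories with involution.
\end{theorem}

There is also a version for arbitrary families. Let $\calf_2$ be the family of subgroups which
contain a member of $\calf$ with index at most two.

\begin{theorem}\label{the:families}
Suppose that $G$ satisfies the $K$-theoretic Farrell-Jones Conjecture with higher coefficients
relative to $\calf$.
\begin{enumerate}
\item\label{families:over} Let $G$ be a normal subgroup of finite index in $\Gamma$, and let $\calf$
be invariant under conjugation by $\Gamma$. Then $\Gamma$ satisfies the same conjecture relative to
$\calf^{\Gamma} = \{W \subseteq \Gamma \mid W \cap G \in \calf\}$;
\item\label{families:L} The assembly map relative to $\calf_2$ is bijective for every Poincar\'e
$G$-category and every localizing invariant of Poincar\'e categories.
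\end{enumerate}
\end{theorem}

The infinite dihedral group shows that $\calf_2$ cannot be replaced by $\calf$. It also shows that
assertion~\eqref{families:over} is false for the $L$-theoretic conjecture of~\cite{BL}, and that this
conjecture relative to a family does not imply the $K$-theoretic one. See Section~\ref{sec:dihedral}.

\begin{remark}\label{rem:open}
We do not know whether it suffices in Theorem~\ref{the:linear} to assume the $K$-theoretic conjecture
for additive $G$-categories. Our proof applies the hypothesis to the $G$-category $\cald \otimes \calt$
of Section~\ref{sec:K_to_all}, and we see no way to build it from additive ones. We also leave
open whether the $L$-theoretic conjecture for $\VCyc$ by itself passes to overgroups of finite index.
\end{remark}

The proofs rest on three ideas from earlier work. First, Efimov~\cite[Section~6]{Efimov} shows that the
$K$-theoretic conjecture is equivalent to the statement that $G$-equivariant localizing motives are
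generated by those induced from virtually cyclic subgroups. Theorem~\ref{the:efimov} is his result,
adapted to arbitrary families and base rings, and our proof is his argument specialized to this situation.
For the groups treated in~\cite{BKW}, the conjecture for all localizing invariants had been obtained there
and by Reis~\cite{Reis}. Second, Hilman-Ramzi~\cite{HR} use cubical filtrations to prove that norms for
finite groups preserve motivic equivalences. Section~\ref{sec:tensor} uses a filtration of this kind.
Third, the hermitian norm $\calc \otimes \calc^{\op}$ of Section~\ref{sec:norm} is a categorical version
of the multiplicative hyperbolic form in the $L$-theoretic transfer of Bartels-L\"uck~\cite{BLBorel},
where unordered pairs and the family $\calf_2$ appear as well. Our contribution is to feed these
non-additive constructions into Efimov's criterion. That the conjectures for $K$- and $L$-theory together
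imply the one for Grothendieck-Witt theory is noted in~\cite{CDH4}.

The paper has the following sections:\\[1mm]
\begin{tabular}{ll}
\ref{sec:stable}. & Stable $G$-categories and assembly maps\\
\ref{sec:proper}. & Proper and finite $G$-categories\\
\ref{sec:K_to_all}. & From $K$-theory to arbitrary localizing invariants\\
\ref{sec:tensor}. & Tensor powers and overgroups of finite index\\
\ref{sec:poincare}. & Poincar\'e $G$-categories\\
\ref{sec:norm}. & The hermitian norm\\
\ref{sec:additive}. & From additive categories with involution to Poincar\'e categories\\
\ref{sec:dihedral}. & The infinite dihedral group\\
\ref{sec:proofs}. & Proof of the main theorems\\
 & References
\end{tabular}

\section{Stable $G$-categories and assembly maps}
\label{sec:stable}

Let $\Catperf$ be the $\infty$-category of small idempotent complete stable $\infty$-categories.
We write $\map(x,y)$ for mapping spectra. A small stable category is \emph{generated} by a set of objects if it is
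the smallest thick subcategory containing them. A \emph{Karoubi sequence} $\calc' \to \calc \to \calc''$
consists of a fully faithful functor and the projection to the idempotent completion $\calc/\calc'$ of the Verdier
quotient. Stable $G$-categories are functors $BG \to \Catperf$, and a sequence of them is a Karoubi sequence if
the underlying sequence is. We use the following standard facts, see for instance~\cite{BGT,BCKW}.

\begin{itemize}
\item $\Catperf$ is symmetric monoidal, and its unit $\one$ is the category of finite spectra. The category
$\calc \otimes \cald$ is generated by the objects $x \otimes y$, and
\[\map(x \otimes y,x' \otimes y') \simeq \map(x,x') \otimes \map(y,y').\]
The tensor product preserves colimits and Karoubi sequences in each variable.

\item Given a Karoubi sequence and $y \in \calc$, there is a unique map $y \to \lambda y$ in $\Ind(\calc)$ whose
fiber lies in $\Ind(\calc')$ and whose target is right orthogonal to $\calc'$. The mapping spectrum in $\calc''$
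between the images of $x$ and $y$ is $\map(x,\lambda y)$.

\item For a stable $G$-category we have $\Ind(\calc_{hG}) \simeq \Ind(\calc)^{hG}$, and the canonical functor
$\iota \colon \calc \to \calc_{hG}$ is the restriction of the left adjoint of the forgetful functor. So the image of $\iota$
generates, and
\begin{equation}\label{eq:orbits}
\map(\iota x,\iota y) \simeq \bigoplus_{g \in G} \map(x,gy).
\end{equation}
In particular $(-)_{hG}$ preserves fully faithful functors and Karoubi sequences.
\end{itemize}

Tensor products of $G$-categories carry the diagonal action. For a $G$-set $S$ let $S \otimes \calc$ be
$\bigoplus_S \calc$ with the diagonal action. For a subgroup $V \subseteq G$, restriction has a left adjoint $\ind_V^G$,
given on underlying categories by a sum over $G/V$. It satisfies the projection formula
$\ind_V^G(\calc) \otimes \cald \simeq \ind_V^G(\calc \otimes \res \cald)$.

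\begin{definition}[Induced category]\label{def:induced}
A \emph{grading} of a stable $G$-category $\calc$ by a $G$-set $S$ is a family of pairwise orthogonal thick
subcategories $\calc_s$, $s \in S$, which generate $\calc$ and satisfy $g\calc_s = \calc_{gs}$. We call $\calc$
\emph{$\calf$-induced} if it has a grading by a $G$-set whose isotropy groups belong to $\calf$.
\end{definition}

A graded $G$-category is the sum of the categories $\ind_{G_s}^G \calc_s$, where $s$ runs through representatives of
the orbits.

\begin{definition}[Localizing invariant]\label{def:localizing}
A \emph{localizing invariant} of stable $G$-categories is a functor $\Phi$ to spectra which preserves the zero object and
filtered colimits and sends Karoubi sequences to cofiber sequences. It is \emph{$\calf$-acyclic} if it vanishes on all
$\calf$-induced categories.
\end{definition}

Localizing invariants preserve arbitrary sums. If $\Phi$ is $\calf$-acyclic, then so is $\Phi(\calc \otimes -)$ for every
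$\calc$. The \emph{assembly map} of a localizing invariant $\Phi$ is
\begin{equation}\label{eq:assembly_Phi}
\colim_{G/V \in \Or(G;\calf)} \Phi(G/V \otimes \calc) \to \Phi(\calc),
\end{equation}
where $\Or(G;\calf)$ is the category of orbits with isotropy in $\calf$. Its source is the value at $E_{\calf}(G)$ of the
$G$-homology theory which sends a $G$-set $S$ to $\Phi(S \otimes \calc)$, see~\cite{DL}. For $\Phi = \bfE((-)_{hG})$ we have
$\Phi(G/V \otimes \calc) \simeq \bfE(\calc_{hV})$, and we recover~\eqref{eq:assembly}. Denote the cofiber
of~\eqref{eq:assembly_Phi} by $\Phi_{\calf}(\calc)$.

\begin{lemma}\label{lem:cofiber}
The functor $\Phi_{\calf}$ is an $\calf$-acyclic localizing invariant. If $\Phi$ is $\calf$-acyclic, then the source
of~\eqref{eq:assembly_Phi} vanishes.
\end{lemma}
\begin{proof}
The functors $G/V \otimes -$ preserve filtered colimits and Karoubi sequences, and take values in $\calf$-induced categories
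for $V \in \calf$. So it only remains to show $\Phi_{\calf}(\ind_W^G \calc) = 0$ for $W \in \calf$. Put
$S = \coprod_{V \in \calf} G/V$. The simplicial $G$-set $S^{\bullet+1}$ is a model for $E_{\calf}(G)$. By the projection formula the
assembly map is
\[
\bigl|\Phi\bigl(\ind_W^G(\res S^{\bullet+1} \otimes \calc)\bigr)\bigr| \to \Phi(\ind_W^G \calc).
\]
A $W$-fixed point of $S$ provides an extra degeneracy, so this is an equivalence.
\end{proof}

From now on we fix a commutative ring spectrum $k$. Let $\bfk$ be the category of perfect $k$-modules with the trivial action.
We only need $k = \IS$, where $\bfk = \one$, and $k = \IZ$. Since $\bfk$ is a commutative algebra in $\Catperf$, it is a retract of
$\bfk \otimes \bfk$.

\begin{definition}[Vanishing property]\label{def:vanishing}
The pair $(G,\calf)$ has the \emph{vanishing property over $k$} if $\Phi(\bfk) = 0$ for every $\calf$-acyclic localizing invariant
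$\Phi$ of stable $G$-categories.
\end{definition}

In this case $\Phi(\calc \otimes \bfk) = 0$ for all such $\Phi$ and all $\calc$. In particular the vanishing property over $\IS$
implies the one over any $k$.

\begin{lemma}\label{lem:inheritance}
Suppose that $(G,\calf)$ has the vanishing property over $k$.
\begin{enumerate}
\item\label{inh:pullback} For every homomorphism $\phi \colon \Gamma \to G$, so does $(\Gamma,\phi^*\calf)$;
\item\label{inh:transitive} Let $\calf'$ be a family of subgroups of $G$ such that $(V,\calf'|_V)$ has the vanishing property over $k$
for all $V \in \calf$. Then so does $(G,\calf')$.
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{inh:pullback} If $\Phi$ is $\phi^*\calf$-acyclic, then its composite with restriction along $\phi$ is $\calf$-acyclic.
\\[1mm]
\eqref{inh:transitive} Let $\Phi$ be $\calf'$-acyclic. Then $\Phi \circ \ind_V^G$ is $\calf'|_V$-acyclic. By the assumption and the projection
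formula, $\Phi(- \otimes \bfk)$ is $\calf$-acyclic. So $\Phi(\bfk \otimes \bfk)$ vanishes, and hence so does its retract $\Phi(\bfk)$.
\end{proof}

\section{Proper and finite $G$-categories}
\label{sec:proper}

Let $P$ be a partially ordered set with a $G$-action. Let $\calp(P)$ be the stable $G$-category of compact objects in
$\Fun(P^{\op},\Sp)$. It is generated by the representable functors $y_p$, and $\map(y_p,y_q)$ is $\IS$ if $p \leq q$ and zero otherwise.
Let $\calt(P) \subseteq \calp(P)$ be generated by the cofibers of the maps $y_p \to y_q$ for $p \leq q$.

\begin{lemma}\label{lem:poset}
Suppose that $P$ is weakly contractible, has isotropy groups in $\calf$, and admits a $G$-invariant strictly increasing function
$h \colon P \to \IN$. Then every $\calf$-acyclic localizing invariant $\Phi$ satisfies
$\Phi(\calc) \simeq \Sigma\Phi(\calt(P) \otimes \calc)$, naturally in $\calc$.
\end{lemma}
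\begin{proof}
The colimit functor $\Fun(P^{\op},\Sp) \to \Sp$ is equivariant and sends $y_p$ to $\IS$. Since $P$ is weakly contractible, its right
adjoint is fully faithful with image the functors that invert all arrows of $P$. These form the right orthogonal of $\calt(P)$. Hence
$\calt(P) \to \calp(P) \to \one$ is a Karoubi sequence of $G$-categories, and it remains to show $\Phi(\calp(P) \otimes \calc) = 0$.

Let $\calp_m$ be generated by the $y_p$ with $h(p) \leq m$. If $h(p) = m$, then $y_p$ is left orthogonal to $\calp_{m-1}$, so mapping spectra out
of $y_p$ are unchanged in $\calp_m/\calp_{m-1}$. Distinct elements of $h^{-1}(m)$ are incomparable. Thus $\calp_m/\calp_{m-1}$ is graded by
$h^{-1}(m)$ and is $\calf$-induced. The claim follows by induction over $m$ and passage to the colimit.
\end{proof}

\begin{definition}[Proper $G$-category]
A stable $G$-category is \emph{proper} if the spectrum $\bigoplus_{g \in G} \map(x,gy)$ is finite for all objects $x,y$.
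\end{definition}

\begin{example}\label{exa:proper}
Let $P$ be the set of pairs $(a,A)$, where $A \subseteq G \times \IN$ is finite and $a \in A$. Put $(a,A) < (b,B)$ if $A \subsetneq B$.
This poset is directed and hence weakly contractible. The $G$-action is free, and $h(a,A) = |A|$ is invariant and strictly increasing. So
Lemma~\ref{lem:poset} applies for every family. Each element has finitely many predecessors, so for given $p,q$ only finitely many $g$ satisfy
$p \leq gq$. Therefore $\calp(P)$ and its subcategory $\calt(P)$ are proper.
\end{example}

Let $\calj \in \Catperf$ be the category freely generated by one arrow. Then $G \otimes \calj$ corepresents the functor sending a stable
$G$-category to its space of arrows. This functor is conservative and preserves filtered colimits. Call a stable $G$-category \emph{finite} if it
lies in the closure of $G \otimes \calj$ under finite colimits. It follows that every stable $G$-category is a filtered colimit of finite ones.

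For stable $G$-categories $\calu$ and $\caln$ put
\[
\calm(\calu,\caln) = \Fun^{\ex}(\calu,\Ind(\caln))^{hG} \simeq \Ind\bigl((\calu^{\op} \otimes \caln)_{hG}\bigr).
\]
Colimits in it are formed objectwise. It contains the category $\Fun_G(\calu,\caln)$ of equivariant exact functors $\calu \to \caln$ as a full
subcategory. Given an exact functor $d \colon \calu \to \Sp$ and $n \in \caln$, let $[d,n] \in \calm(\calu,\caln)$ be the free equivariant object on
the functor $d(-) \otimes n$. Its underlying functor is
\begin{equation}\label{eq:free}
u \mapsto \bigoplus_{g \in G} d(g^{-1}u) \otimes gn.
\end{equation}
Identify $\calu^{\op}$ with the category of corepresentable functors $\calu \to \Sp$. For $d \in \calu^{\op}$ the objects $[d,n]$ are the compact
generators $\iota(d \otimes n)$.

\begin{lemma}\label{lem:compact}
Let $\calu$ be finite.
\begin{enumerate}
\item\label{compact:functor} Every object of $\Fun_G(\calu,\caln)$ is compact in $\calm(\calu,\caln)$;
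\item\label{compact:dual} Let $d \colon \calu \to \Sp$ be an exact functor such that $\bigoplus_{g} d(gu)$ is a finite spectrum for every $u$.
Then $d$ is corepresentable.
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{compact:functor} This is clear for $\calu = 0$. For $\calu = G \otimes \calj$ it says that an arrow between compact objects of $\Ind(\caln)$ is
compact in the category of arrows. The functor $\calm(-,\caln)$ sends pushouts to pullbacks along colimit preserving functors. In such a pullback an
object with compact components is compact. So the claim is inherited by pushouts.
\\[1mm]
\eqref{compact:dual} Take $\caln = G \otimes \one$. Then $\Ind(\caln) = \prod_G \Sp$ is coinduced, so
$\calm(\calu,\caln) \simeq \Fun^{\ex}(\calu,\Sp) \simeq \Ind(\calu^{\op})$. Here $d$ corresponds to $u \mapsto (d(g^{-1}u))_{g \in G}$, which takes
values in $\caln$ by assumption. So $d$ is compact by~\eqref{compact:functor}.
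\end{proof}

For finite $\calu$ let $\cald \subseteq \calu^{\op}$ be the $G$-invariant thick subcategory of the functors $d$ appearing in
Lemma~\ref{lem:compact}~\eqref{compact:dual}. Then $(\cald \otimes \caln)_{hG}$ is the thick subcategory of $\calm(\calu,\caln)$ generated by the
objects $[d,n]$ with $d \in \cald$. For these the functor~\eqref{eq:free} takes values in $\caln$. We obtain a fully faithful functor, natural in $\caln$,
\begin{equation}\label{eq:Theta}
\Theta_{\caln} \colon (\cald \otimes \caln)_{hG} \to \Fun_G(\calu,\caln).
\end{equation}

\begin{lemma}\label{lem:Theta}
If $\calu$ is finite and $\calt$ is proper, then $\Theta_{\calt}$ is an equivalence.
\end{lemma}
\begin{proof}
Let $f \in \Fun_G(\calu,\calt)$. The identity of $\calt$, like any object of $\calm(\calt,\calt)$, lies in the localizing subcategory generated by the
objects $[\map(s,-),t]$ for $s,t \in \calt$. Restriction along $f$ preserves colimits. It sends the identity to $f$ and $[\map(s,-),t]$ to
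$[\map(s,f(-)),t]$. Since $\calt$ is proper, $\map(s,f(-))$ belongs to $\cald$ by Lemma~\ref{lem:compact}~\eqref{compact:dual}. So $f$ lies in the
localizing subcategory generated by $(\cald \otimes \calt)_{hG}$. It is compact by Lemma~\ref{lem:compact}~\eqref{compact:functor}, and therefore lies in
$(\cald \otimes \calt)_{hG}$ by~\cite[Lemma~2.2]{Neeman}.
\end{proof}

\section{From $K$-theory to arbitrary localizing invariants}
\label{sec:K_to_all}

Blumberg-Gepner-Tabuada construct a universal localizing invariant $U$ on $\Catperf$ and prove that $\bfK(\cale) \simeq \map(U(\one),U(\cale))$,
see~\cite[Theorems~1.1 and~1.3]{BGT}. We need the following consequence. Let $\bfE$ be a localizing invariant on $\Catperf$ and $z \in \pi_m\bfE(\one)$.
Then there is a natural transformation
\begin{equation}\label{eq:BGT}
\Sigma^m \bfK \to \bfE
\end{equation}
which sends the class in $K_0(\cale)$ of an object $e$ to the image of $z$ under the exact functor $\one \to \cale$, $\IS \mapsto e$.

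\begin{theorem}[Compare {\cite[Section~6]{Efimov}}]\label{the:efimov}
The following are equivalent.
\begin{enumerate}
\item\label{efimov:surj} For every stable $G$-category $\calc$, the $K$-theoretic assembly map relative to $\calf$ with coefficients in $\calc \otimes \bfk$ is
surjective on $\pi_0$;
\item\label{efimov:van} $(G,\calf)$ has the vanishing property over $k$;
\item\label{efimov:iso} For every stable $G$-category $\calc$, the $K$-theoretic assembly map relative to $\calf$ with coefficients in $\calc \otimes \bfk$ is
an equivalence.
\end{enumerate}
\end{theorem}
\begin{proof}
The implication \eqref{efimov:van}$\Rightarrow$\eqref{efimov:iso} follows from Lemma~\ref{lem:cofiber}, and
\eqref{efimov:iso}$\Rightarrow$\eqref{efimov:surj} is trivial.

Assume~\eqref{efimov:surj}. It suffices to show that $\Phi(\one) \to \Phi(\bfk)$ is zero on homotopy groups for every $\calf$-acyclic $\Phi$. Indeed, applying
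this to $\Phi(\bfk \otimes -)$ shows that the split injection $\Phi(\bfk) \to \Phi(\bfk \otimes \bfk)$ is zero on homotopy groups. Let $\calt$ be the proper
$G$-category $\calt(P)$ of Example~\ref{exa:proper}. By Lemma~\ref{lem:poset} we have to show that $\Phi(\calt) \to \Phi(\calt \otimes \bfk)$ is zero on homotopy
groups.

Any element of $\pi_m\Phi(\calt)$ has the form $f_*z$ for a finite $G$-category $\calu$, an equivariant functor $f \colon \calu \to \calt$ and
$z \in \pi_m\Phi(\calu)$. Let $\cald$ be associated to $\calu$ as in Section~\ref{sec:proper}. The functor $\cale \mapsto \Phi(\calu \otimes \cale)$, where $G$ acts
trivially on $\cale$, is a localizing invariant on $\Catperf$. So~\eqref{eq:BGT} and~\eqref{eq:Theta}, followed by evaluation, give a map
\[
\theta_{\caln} \colon \Sigma^m\bfK\bigl((\cald \otimes \caln)_{hG}\bigr) \to \Phi\bigl(\calu \otimes \Fun_G(\calu,\caln)\bigr) \to \Phi(\caln)
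\]
which is natural in the $G$-category $\caln$. It sends the class of an object $\xi$ to $\Theta_{\caln}(\xi)_*z$. By Lemma~\ref{lem:Theta} the element $f_*z$ is
$\theta_{\calt}$ of a class in $K_0$. Hence its image in $\pi_m\Phi(\calt \otimes \bfk)$ is $\theta_{\calt \otimes \bfk}$ of a class in $K_0$.

Naturality of $\theta$ yields for every $\caln$ a commutative square
\[
\begin{array}{ccc}
\displaystyle\colim_{G/V \in \Or(G;\calf)} \Sigma^m\bfK\bigl((G/V \otimes \cald \otimes \caln)_{hG}\bigr) & \longrightarrow &
\Sigma^m\bfK\bigl((\cald \otimes \caln)_{hG}\bigr)\\[2mm]
\big\downarrow & & \big\downarrow{\scriptstyle\theta_{\caln}}\\[2mm]
\displaystyle\colim_{G/V \in \Or(G;\calf)} \Phi(G/V \otimes \caln) & \longrightarrow & \Phi(\caln).
\end{array}
\]
The lower left corner vanishes by Lemma~\ref{lem:cofiber}. For $\caln = \calt \otimes \bfk$ the upper arrow is the suspended assembly map with coefficients in
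$\cald \otimes \calt \otimes \bfk$, so it is surjective on $\pi_m$. Thus $\theta_{\calt \otimes \bfk}$ is zero on $\pi_m$.
\end{proof}

\section{Tensor powers and overgroups of finite index}
\label{sec:tensor}

Let $I$ be a set with $n$ elements and let $\calc_i' \to \calc_i \to \calc_i''$ be a Karoubi sequence for each $i \in I$. For $J \subseteq I$ consider
\[
\calc_J = \bigotimes_{i \in J} \calc_i \otimes \bigotimes_{i \notin J} \calc_i',
\qquad
\overline{\calc}_J = \bigotimes_{i \in J} \calc_i'' \otimes \bigotimes_{i \notin J} \calc_i'.
\]
Each $\calc_J$ is a thick subcategory of $\calc_I$. Let $\cale_j \subseteq \calc_I$ be generated by the $\calc_J$ with $|J| \leq j$. So
$\cale_0 = \bigotimes_i \calc_i'$ and $\cale_n = \bigotimes_i \calc_i$.

\begin{lemma}\label{lem:cube}
Let $1 \leq j \leq n$. The thick subcategories of $\cale_j/\cale_{j-1}$ generated by the images of the $\calc_J$ with $|J| = j$ are pairwise orthogonal, and the one
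belonging to $J$ is the quotient $\overline{\calc}_J$ of $\calc_J$. In particular $\cale_n/\cale_{n-1} \simeq \bigotimes_i \calc_i''$.
\end{lemma}
\begin{proof}
Let $|J| = j$ and $y = \bigotimes_i y_i \in \calc_J$. Put $\lambda_J y = \bigotimes_{i \in J} \lambda y_i \otimes \bigotimes_{i \notin J} y_i$. The map
$y \to \lambda_J y$ is a composite of $j$ maps, each of which has its fiber in $\Ind(\calc_{J \setminus \{i\}})$ for some $i \in J$. So its fiber lies in
$\Ind(\cale_{j-1})$.

Let $x = \bigotimes_i x_i \in \calc_{J'}$ with $J \not\subseteq J'$, and choose $i \in J \setminus J'$. Then $\map(x,\lambda_J y)$ has the tensor factor
$\map(x_i,\lambda y_i) = 0$. This shows first that $\lambda_J y$ is right orthogonal to $\cale_{j-1}$. Hence $\map(-,\lambda_J y)$ computes maps into $y$ in
$\cale_j/\cale_{j-1}$. It then shows the asserted orthogonality. Finally, for $x \in \calc_J$ the spectrum $\map(x,\lambda_J y)$ is the mapping spectrum in
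$\overline{\calc}_J$. The projection $\calc_J \to \overline{\calc}_J$ is a composite of Karoubi quotients, and the last claim follows.
\end{proof}

\begin{theorem}\label{the:overgroups}
Let $G$ be a normal subgroup of finite index in $\Gamma$, and let $\calf$ be a family of subgroups of $G$ which is invariant under conjugation by $\Gamma$. If
$(G,\calf)$ has the vanishing property over $k$, then so does $(\Gamma,\calf^{\Gamma})$.
\end{theorem}
\begin{proof}
We use induction over the order $n$ of $Q = \Gamma/G$. The case $n = 1$ is trivial. Let $n \geq 2$, let $\Phi$ be an $\calf^{\Gamma}$-acyclic localizing invariant of
stable $\Gamma$-categories, and put $\Psi = \Phi(- \otimes \bfk)$. For $G \subseteq \Gamma' \subsetneq \Gamma$ the invariant $\Phi \circ \ind_{\Gamma'}^{\Gamma}$ is
$\calf^{\Gamma'}$-acyclic. So $\Psi \circ \ind_{\Gamma'}^{\Gamma} = 0$ by the induction hypothesis and the projection formula. In other words:
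\begin{equation}\label{eq:no_fixed_points}
\text{$\Psi$ vanishes on $\Gamma$-categories graded by a $Q$-set without fixed points.}
\end{equation}

Choose a set theoretic section $\sigma \colon Q \to \Gamma$ with $\sigma(1) = 1$, and write $\overline{\gamma}$ for the class of $\gamma$ in $Q$. We obtain the homomorphism
\[
\Gamma \to G \wr Q, \quad
\gamma \mapsto \Bigl(\bigl(\sigma(q)^{-1}\gamma\,\sigma(\overline{\gamma}^{-1}q)\bigr)_{q \in Q},\overline{\gamma}\Bigr).
\]
For a stable $G$-category $\calc$, the symmetric monoidal structure on $\Catperf$ makes $\calc^{\otimes Q}$ a $G \wr Q$-category and hence a $\Gamma$-category. Define
\[
\Psi'(\calc) = \Psi(\calc^{\otimes Q}).
\]
We claim that $\Psi'$ is an $\calf$-acyclic localizing invariant of stable $G$-categories.

It preserves the zero object and filtered colimits. Given a Karoubi sequence $\calc' \to \calc \to \calc''$ of $G$-categories, the filtration of $\calc^{\otimes Q}$ by the
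$\cale_j$ is $\Gamma$-invariant. By Lemma~\ref{lem:cube} the quotient $\cale_j/\cale_{j-1}$ is graded by the set of $j$-element subsets of $Q$. For $0 < j < n$ this $Q$-set has
no fixed point. So $\Psi'(\calc') = \Psi(\cale_0) \to \Psi(\cale_{n-1})$ is an equivalence by~\eqref{eq:no_fixed_points}. Since
$\cale_{n-1} \to \calc^{\otimes Q} \to (\calc'')^{\otimes Q}$ is a Karoubi sequence, $\Psi'$ is localizing.

If $\calc$ is graded by the $G$-set $S$, then $\calc^{\otimes Q}$ is graded by the $\Gamma$-set $S^Q$. An element of $G$ which fixes $(s_q)_{q \in Q}$ fixes $s_1$. So if $S$ has
isotropy in $\calf$, then $S^Q$ has isotropy in $\calf^{\Gamma}$. This proves the claim.

We conclude $\Phi(\bfk^{\otimes Q} \otimes \bfk) = \Psi'(\bfk) = 0$. Since $\bfk$ is a commutative algebra, the unit and the multiplication are equivariant and exhibit $\bfk$
as a retract of $\bfk^{\otimes Q} \otimes \bfk$. Hence $\Phi(\bfk) = 0$.
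\end{proof}

\section{Poincar\'e $G$-categories}
\label{sec:poincare}

By a \emph{Poincar\'e category} we mean an idempotent complete Poincar\'e $\infty$-category in the sense of~\cite{CDH1}. They form an $\infty$-category $\Catp$. Colimits and
tensor products are always followed by idempotent completion. We recall what we need.

\begin{itemize}
\item A Poincar\'e structure on $\calb \in \Catperf$ amounts to a triple $(B,\Lambda,\alpha)$. Here $B$ is a symmetric bilinear functor of the form $B(x,y) = \map(x,Dy)$ for a
perfect duality $D$. The \emph{linear part} $\Lambda \colon \calb^{\op} \to \Sp$ is an exact functor, which we view as an object of $\Ind(\calb)$. Finally
$\alpha \colon \Lambda(x) \to B(x,x)^{tC_2}$ is a natural transformation~\cite[Sections~1.2 and~1.3]{CDH1}. A Poincar\'e functor is an equivalence if it is one on underlying
categories and on linear parts. The structure is \emph{quadratic} if $\Lambda = 0$.

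\item $\Catp$ has all colimits. They are computed on underlying categories, and the linear part of a colimit is the colimit of the left Kan extensions of the linear
parts~\cite[Section~6.1]{CDH1}.

\item $\Catp$ is closed symmetric monoidal. The tensor product is given by the tensor products of the underlying categories, of the bilinear parts and of the linear
parts. The unit is $\one$ with $B(\IS,\IS) = \IS$, $\Lambda(\IS) = \IS$ and the unit map $\IS \to \IS^{tC_2}$ as $\alpha$~\cite[Sections~4.1, 5.1, 5.2 and~6.2]{CDH1}.

\item The forgetful functor $\Catp \to \Catperf$ has a left adjoint $\Hyp$. The category $\Hyp(\calc)$ is $\calc \oplus \calc^{\op}$ with the duality exchanging the summands and
with $\Lambda = 0$~\cite[Section~7.2]{CDH1}.

\item Poincar\'e functors $\calb' \xrightarrow{i} \calb \xrightarrow{p} \calb''$ form a \emph{Poincar\'e-Karoubi sequence} if they form a Karoubi sequence and the maps
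$\Lambda' \to i^*\Lambda$ and $p_!\Lambda \to \Lambda''$ are equivalences. Here $i^*$ is restriction and $p_!$ is left Kan extension; the corresponding conditions for the bilinear parts
hold automatically. Every duality invariant thick subcategory of $\calb$ gives rise to such a sequence~\cite[Sections~1.1 and~1.3]{CDH2}.
\end{itemize}

A \emph{Poincar\'e $G$-category} is a functor $BG \to \Catp$. Definitions~\ref{def:induced} and~\ref{def:localizing} carry over to Poincar\'e $G$-categories, where the pieces of a
grading are required to be duality invariant and Karoubi sequences are replaced by Poincar\'e-Karoubi sequences. A graded Poincar\'e $G$-category is again a sum of induced ones, as one
sees on underlying categories and linear parts.

The description above shows that $\Hyp$, induction, $S \otimes -$ and $- \otimes \calb$ preserve filtered colimits and exact sequences of the relevant kind. The same holds for
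$(-)_{hG}$. Namely, the linear part of $\calb_{hG}$ is $\colim_{BG} \iota_!\Lambda$. Under $\Ind(\calb_{hG}) \simeq \Ind(\calb)^{hG}$ this is $\Lambda$ with its equivariant structure, and
$i^*$ and $p_!$ are computed on underlying objects. Consequently $\bfE((-)_{hG})$ is a localizing invariant of Poincar\'e $G$-categories for every localizing invariant $\bfE$ on $\Catp$.
The assembly map~\eqref{eq:assembly_Phi} is defined as before, and Lemma~\ref{lem:cofiber} holds with the same proof.

\begin{example}[$L$-theory and Grothendieck-Witt theory]\label{exa:L}
In~\cite[Main Theorem and Proposition~B]{CDH4} functors $\IL \simeq L^{\minf}$ and $\GW$ are constructed which send Poincar\'e-Karoubi sequences to cofiber sequences. They fit into natural
cofiber sequences
\begin{equation}\label{eq:rothenberg}
\bfK_{hC_2} \to \GW \to \IL, \qquad L \to \IL \to (\bfK/\bfK^{\mathrm{cn}})^{tC_2},
\end{equation}
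also for Poincar\'e $\infty$-categories that are not idempotent complete. Here $L$ is undecorated $L$-theory and $\bfK^{\mathrm{cn}}$ is connective $K$-theory. The functors $L$, $\bfK$ and
$\bfK^{\mathrm{cn}}$ preserve filtered colimits. The spectrum $\bfK/\bfK^{\mathrm{cn}}$ has no homotopy in positive degrees, and the Tate construction preserves filtered colimits of such
spectra. So $\IL$ and $\GW$ are localizing invariants in our sense.
\end{example}

\section{The hermitian norm}
\label{sec:norm}

Let $\calc \in \Catperf$. We write $(x,y)$ for the object $x \otimes y$ of $\calc \otimes \calc^{\op}$. Exact functors on this category, and transformations between them, are specified by their
values on such pairs. Put
\[
B\bigl((x,y),(x',y')\bigr) = \map(x,y') \otimes \map(x',y), \qquad \Lambda(x,y) = \map(x,y).
\]
The flip of the two tensor factors makes $B$ symmetric. It is represented by the perfect duality $D(x,y) = (y,x)$. We have $B((x,y),(x,y)) = \Lambda(x,y) \otimes \Lambda(x,y)$ with the flip
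action, and we let $\alpha$ be the Tate diagonal of $\Lambda(x,y)$, see~\cite[Section~III.1]{NS}.

\begin{definition}[Hermitian norm]
The \emph{hermitian norm} $N(\calc)$ is the category $\calc \otimes \calc^{\op}$ with the Poincar\'e structure $(B,\Lambda,\alpha)$.
\end{definition}

The formulas for $B$, $\Lambda$ and $\alpha$ make sense for any spectrum valued functor of two variables which is exact in each, in place of $\map$. They are functorial in it and commute with
restriction. Given an exact functor $f$, the transformation $\map(x,y) \to \map(fx,fy)$ therefore makes $f \otimes f^{\op}$ a hermitian functor, and it commutes with the dualities. So we obtain a
functor $N \colon \Catperf \to \Catp$, and hence a functor from stable to Poincar\'e $G$-categories. It preserves filtered colimits, because tensor products and mapping spectra do. The Tate
diagonal of $\IS$ is the unit map, so $N(\one)$ is the unit of $\Catp$.

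\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item\label{norm:induced} If $\calc$ is $\calf$-induced, then $N(\calc)$ is $\calf_2$-induced;
\item\label{norm:sequence} Let $\calc' \xrightarrow{i} \calc \xrightarrow{p} \calc''$ be a Karoubi sequence of stable $G$-categories. Then $N(i)$ factors through a Poincar\'e $G$-category $\cale$
such that there are Poincar\'e-Karoubi sequences of $G$-categories
\[
N(\calc') \to \cale \to \Hyp\bigl(\calc' \otimes (\calc'')^{\op}\bigr), \qquad \cale \to N(\calc) \xrightarrow{N(p)} N(\calc'').
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{norm:induced} Let $\calc$ be graded by $S$. Then $N(\calc)$ is graded by the $G$-set of unordered pairs $\{s,t\}$, where $s = t$ is allowed. The piece belonging to $\{s,t\}$ is generated by
$\calc_s \otimes \calc_t^{\op}$ and $\calc_t \otimes \calc_s^{\op}$. The isotropy group of $\{s,t\}$ contains $G_s \cap G_t$ with index at most two.
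\\[1mm]
\eqref{norm:sequence} Let $\cale \subseteq N(\calc)$ be generated by the pairs with at least one entry in $\calc'$. It is invariant under $G$ and under the duality, and we restrict the Poincar\'e
structure to it. Since $i$ is fully faithful, the structure of $N(\calc')$ is restricted from $N(\calc)$ as well. Apply Lemma~\ref{lem:cube} to the given sequence and its opposite. It shows that the
underlying category of $N(\calc)/\cale$ is that of $N(\calc'')$. It also shows that $\cale/N(\calc')$ is the orthogonal sum of the $G$-categories $\calc' \otimes (\calc'')^{\op}$ and
$\calc'' \otimes (\calc')^{\op}$. The duality exchanges these summands.

It remains to compute linear parts. Put $j = i \otimes i^{\op}$ and $q = p \otimes p^{\op}$. Identify $\Ind(\calc \otimes \calc^{\op})$ with the category of colimit preserving endofunctors of
$\Ind(\calc)$, so that $\Lambda$ becomes the identity. Then the cofiber sequence $i_!i^* \to \id \to p^*p_!$ of endofunctors reads
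\[
j_!\Lambda' \to \Lambda \to q^*\Lambda''.
\]
Applying $q_!$ gives $q_!\Lambda \simeq \Lambda''$, so the second sequence is a Poincar\'e-Karoubi sequence. The functor $q^*\Lambda''$ vanishes on $\cale$. Hence $\Lambda|_{\cale}$ is left Kan extended
from $N(\calc')$, and the linear part of $\cale/N(\calc')$ is zero. So the equivariant Poincar\'e functor
\[\Hyp(\calc' \otimes (\calc'')^{\op}) \to \cale/N(\calc')\]
adjoint to the inclusion of the first summand is an equivalence on underlying categories and on linear parts.
\end{proof}

\begin{theorem}\label{the:hermitian}
Suppose that $(G,\calf)$ has the vanishing property over $k$. Let $\Phi$ be an $\calf_2$-acyclic localizing invariant of Poincar\'e $G$-categories. Then $\Phi(N(\bfk) \otimes \calb) = 0$ for every
Poincar\'e $G$-category $\calb$. In particular $\Phi = 0$ if $k = \IS$.
\end{theorem}
\begin{proof}
Since $\Phi(- \otimes \calb)$ is again $\calf_2$-acyclic, it suffices to show $\Phi(N(\bfk)) = 0$. The composite $\Phi \circ \Hyp$ is an $\calf$-acyclic localizing invariant of stable $G$-categories. Hence
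\begin{equation}\label{eq:hyp}
\Phi\bigl(\Hyp(\calc \otimes \bfk)\bigr) = 0 \quad \text{for all stable $G$-categories $\calc$.}
\end{equation}
Define $\Psi(\calc) = \Phi(N(\calc \otimes \bfk))$. This functor preserves the zero object and filtered colimits. Given a Karoubi sequence, tensor it with $\bfk$ and apply
Lemma~\ref{lem:norm}~\eqref{norm:sequence}. The hyperbolic term is killed by $\Phi$ because of~\eqref{eq:hyp}. So $\Psi$ is a localizing invariant of stable $G$-categories. It is $\calf$-acyclic by
Lemma~\ref{lem:norm}~\eqref{norm:induced}. Therefore $\Psi(\bfk) = \Phi(N(\bfk \otimes \bfk))$ vanishes, and so does its retract $\Phi(N(\bfk))$.
\end{proof}

\section{From additive categories with involution to Poincar\'e categories}
\label{sec:additive}

For an additive category $\cala$ let $\Ch(\cala)$ be the idempotent completion of the stable $\infty$-category of bounded chain complexes over $\cala$, with chain homotopy equivalences inverted. An
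involution on $\cala$ induces a duality on $\Ch(\cala)$, and we then equip $\Ch(\cala)$ with the quadratic Poincar\'e structure.

The functor $\IL$ of Example~\ref{exa:L} is constructed as an extension of the classical $L^{\minf}$ of rings. We include the comparison for additive categories.

\begin{lemma}\label{lem:ranicki}
For additive categories with involution there is a natural equivalence $\bfL^{\minf}(\cala) \simeq \IL(\Ch(\cala))$.
\end{lemma}
\begin{proof}
In this proof we evaluate $L$, $\IL$, $\bfK^{\mathrm{cn}}$ and $\bfK$ on an additive category with involution by passing to bounded chain complexes, without idempotent completion. Then $L(\cala)$ is
Ranicki's quadratic $L$-theory spectrum, and $\IL(\cala) \simeq \IL(\Ch(\cala))$.

Let $\cala_j$ be the category of $\IZ^j$-graded objects in $\cala$ and bounded morphisms. Let $\cala_{j+1}^{\pm} \subseteq \cala_{j+1}$ consist of the objects whose support is bounded below, respectively above,
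in the last coordinate. The intersection of these two subcategories is equivalent to $\cala_j$, and both carry an Eilenberg swindle compatible with the involution. For each of the four functors $E$ we get
maps $E(\cala_j) \to \Omega E(\cala_{j+1})$, and
\[\bfL^{\minf}(\cala) = \colim_j \Omega^j L(\cala_j),\]
see~\cite[Section~17]{Ranicki} and~\cite[Section~4]{CarlssonP}.

The inclusions $\cala_j \subseteq \cala_{j+1}^+$ and $\cala_{j+1}^- \subseteq \cala_{j+1}$ are Karoubi filtrations with the same quotient. So they induce Karoubi sequences on chain complexes~\cite{CardenasP},
and these are Poincar\'e-Karoubi sequences since all linear parts vanish. Hence $\IL(\cala_j) \to \Omega\IL(\cala_{j+1})$ is an equivalence. By~\eqref{eq:rothenberg} we obtain a natural cofiber sequence
\[
\bfL^{\minf}(\cala) \to \IL(\cala) \to \colim_j Y_j^{tC_2}, \qquad Y_j = \Omega^j(\bfK/\bfK^{\mathrm{cn}})(\cala_j).
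\]
The homotopy groups of $Y_j$, and hence those of $Y_j^{hC_2}$, vanish above degree $-j$. So the colimits of $Y_j$, of $(Y_j)_{hC_2}$ and of $Y_j^{hC_2}$ are zero. Thus the third term is zero.
\end{proof}

\begin{lemma}\label{lem:additive}
Suppose that $(G,\calf)$ has the vanishing property over $\IZ$.
\begin{enumerate}
\item\label{additive:K} The $K$-theoretic assembly map relative to $\calf$ is bijective for every additive $G$-category;
\item\label{additive:L} The $L$-theoretic assembly map relative to $\calf_2$ is bijective for every additive $G$-category with involution.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cala$ be an additive $G$-category, possibly with involution. The assembly map of~\cite{BL} is built from the homotopy colimits $\int_{\mathcal{G}^G(S)} \cala$ over the transport groupoids of transitive
$G$-sets $S$. There is a canonical functor, natural in $S$,
\[
(S \otimes \Ch(\cala))_{hG} \to \Ch\Bigl(\int_{\mathcal{G}^G(S)} \cala\Bigr).
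\]
Its image generates, and by~\eqref{eq:orbits} it is fully faithful on the generators given by objects of $\cala$. So it is an equivalence. In the presence of an involution it is a Poincar\'e functor between quadratic
Poincar\'e categories and thus an equivalence in $\Catp$. By Lemma~\ref{lem:ranicki} and its well known analogue for $K$-theory, the assembly maps for $\cala$ are those for $\Ch(\cala)$.

Let $\bfZ$ be the category $\bfk$ for $k = \IZ$. It is $\Ch$ of the category of finitely generated free abelian groups.
\\[1mm]
\eqref{additive:K} The functor $(x,A) \mapsto x \otimes_{\IZ} A$ exhibits $\Ch(\cala)$ as an equivariant retract of $\bfZ \otimes \Ch(\cala)$. Apply Theorem~\ref{the:efimov}.
\\[1mm]
\eqref{additive:L} For finitely generated free abelian groups $x,y$ and $A \in \cala$ consider $x \otimes_{\IZ} y^* \otimes_{\IZ} A$. This functor is additive in each variable and equivariant. The canonical isomorphism
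$(x \otimes y^* \otimes A)^* \cong y \otimes x^* \otimes A^*$ makes it compatible with the involutions. Passing to chain complexes gives an equivariant duality preserving functor
\[
N(\bfZ) \otimes \Ch(\cala) \to \Ch(\cala).
\]
Source and target are quadratic, so this is a Poincar\'e functor. Its composite with $\Ch(\cala) \simeq N(\one) \otimes \Ch(\cala) \to N(\bfZ) \otimes \Ch(\cala)$ is an equivalence. Now apply
Theorem~\ref{the:hermitian} to the cofiber of the assembly map of $\IL((-)_{hG})$ relative to $\calf_2$, which is $\calf_2$-acyclic by Lemma~\ref{lem:cofiber}.
\end{proof}

\section{The infinite dihedral group}
\label{sec:dihedral}

Let $D_{\infty}$ be the isometry group of $\IZ$. Let $\Fin \subseteq \Cyc$ be its families of finite and of cyclic subgroups. For the $K$-theory of rings the next lemma goes back to Davis-Khan-Ranicki~\cite{DKR}.

\begin{lemma}\label{lem:dihedral}
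The pair $(D_{\infty},\Cyc)$ has the vanishing property over $\IS$.
\end{lemma}
\begin{proof}
Let $P$ be the poset of vertices $v_i = i$ and edges $e_i = [i,i+1]$ of the real line. By Lemma~\ref{lem:poset} it suffices to show that $\calt(P)$ is $\Cyc$-induced. It is generated by the cofibers $a_i$ of
$y_{v_i} \to y_{e_i}$ and the cofibers $b_i$ of $y_{v_{i+1}} \to y_{e_i}$. The functor $b_j$ is supported on $\{e_j,v_j\}$, and $b_j(e_j) \to b_j(v_j)$ is an equivalence. So $\map(a_i,b_j)$, which is the fiber of
$b_j(e_i) \to b_j(v_i)$, vanishes for all $i,j$. By symmetry $\map(b_j,a_i) = 0$. Translations preserve the subcategories generated by the $a_i$ and by the $b_i$, and reflections exchange them. So $\calt(P)$ is graded by
$D_{\infty}/\IZ$.
\end{proof}

\begin{example}[Sharpness of Theorem~\ref{the:families}]
The $L$-theoretic assembly map for $\IZ$ relative to the trivial family is bijective for all additive categories with involution and $\IZ$-action, see~\cite[Chapter~13]{Lbook}. The $K$-theoretic one is not, because of the
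Nil-terms in the Bass-Heller-Swan decomposition.

By the transitivity principle, the source of the assembly map for $L_2^{\minf}(\IZ[D_{\infty}])$ is the same for $\Fin$ and for $\Cyc$. It is finitely generated, as the real line is a cocompact model for
$E_{\Fin}(D_{\infty})$. The target is not finitely generated because of Cappell's UNil-groups~\cite{Cappell,CD}. (The decoration plays no role for this ring.) So the $L$-theoretic conjecture fails for $(D_{\infty},\Cyc)$ and
for $(D_{\infty},\Fin)$.

Together with Lemma~\ref{lem:dihedral}, the first failure shows that $\calf_2$ cannot be replaced by $\calf$ in Theorem~\ref{the:families}~\eqref{families:L}. The second shows that
Theorem~\ref{the:families}~\eqref{families:over} does not hold for the $L$-theoretic conjecture, since $\Fin = \{1\}^{D_{\infty}}$ for the subgroup $\IZ \subseteq D_{\infty}$.
\end{example}

\section{Proof of the main theorems}
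\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{the:families}]
By Theorem~\ref{the:efimov} the conjecture relative to a family is equivalent to the vanishing property over $\IS$. So~\eqref{families:over} is Theorem~\ref{the:overgroups}. For~\eqref{families:L} apply
Theorem~\ref{the:hermitian} with $k = \IS$ to the cofiber of the assembly map of $\bfE((-)_{hG})$ relative to $\calf_2$.
\end{proof}

\begin{lemma}\label{lem:wreath}
Suppose that $(G,\VCyc)$ has the vanishing property over $k$. Then so does $(\Gamma,\phi^*\VCyc)$ for every finite group $F$ and every homomorphism $\phi \colon \Gamma \to G \wr F$.
\end{lemma}
\begin{proof}
First let $(G_1,\VCyc)$ and $(G_2,\VCyc)$ have the property. Apply Lemma~\ref{lem:inheritance}~\eqref{inh:pullback} to the two projections and then Lemma~\ref{lem:inheritance}~\eqref{inh:transitive}. This shows that
$G_1 \times G_2$ has the property for the family of subgroups with virtually cyclic image in both factors. These subgroups are virtually abelian. They satisfy the $K$-theoretic conjecture with higher coefficients
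by~\cite[Theorem~1.7]{BKW}, and so have the vanishing property for $\VCyc$ by Theorem~\ref{the:efimov}. Another application of Lemma~\ref{lem:inheritance}~\eqref{inh:transitive} gives the property for
$(G_1 \times G_2,\VCyc)$.

Hence $(G^F,\VCyc)$ has the property. A group with a virtually cyclic subgroup of finite index is virtually cyclic. So Theorem~\ref{the:overgroups} gives the property for $(G \wr F,\VCyc)$, and
Lemma~\ref{lem:inheritance}~\eqref{inh:pullback} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Assume~\eqref{main:surj}. By Theorem~\ref{the:efimov} and Lemma~\ref{lem:wreath} all pairs $(\Gamma,\phi^*\VCyc)$ have the vanishing property over $\IS$, and hence over $\IZ$. Note that
$(\phi^*\VCyc)_2 = \phi^*\VCyc$. Now~\eqref{main:full} follows from Theorem~\ref{the:efimov} and Lemma~\ref{lem:additive} for $\phi = \id$, and~\eqref{main:poincare} follows from Theorem~\ref{the:efimov} and
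Theorem~\ref{the:families}~\eqref{families:L}.

The implications \eqref{main:full}$\Rightarrow$\eqref{main:K}$\Rightarrow$\eqref{main:surj} are trivial. To deduce~\eqref{main:K} from~\eqref{main:poincare}, take $F = \{1\}$, $\phi = \id$, $\calb = \Hyp(\calc)$, and for
$\bfE$ the $K$-theory of the underlying category. The assembly map for $\calc$ is a retract of the one for $\calb$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:linear}]
The categories $\calc \otimes \bfZ$ are $\IZ$-linear. So $(G,\VCyc)$ has the vanishing property over $\IZ$ by Theorem~\ref{the:efimov}. Apply Lemma~\ref{lem:wreath} and Lemma~\ref{lem:additive}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:commensurable}, \ref{cor:crossed} and~\ref{cor:known}]
The conjecture of Definition~\ref{def:higher} passes to subgroups by Theorem~\ref{the:efimov} and Lemma~\ref{lem:inheritance}~\eqref{inh:pullback}. It passes to finite wreath products by Theorem~\ref{the:main}. For an
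overgroup of finite index, pass to the normal core and use Theorem~\ref{the:families}~\eqref{families:over}. This proves Corollary~\ref{cor:commensurable}.

In the situation of Corollary~\ref{cor:crossed}, the group $\Gamma$ therefore satisfies the $L$-theoretic conjecture with coefficients in additive categories with involution, by Theorem~\ref{the:main}.
By~\cite[Theorem~0.4]{BL} this includes the case of crossed product rings.

The groups in Corollary~\ref{cor:known} satisfy the $K$-theoretic conjecture with higher coefficients by~\cite[Theorem~1.7]{BKW}. Apply Theorem~\ref{the:main}~\eqref{main:poincare} and Example~\ref{exa:L}.
\end{proof}

\end{document}
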